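\documentclass[reqno,centertags,11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Lcl}{L^{\mathrm{cl}}_d}
\newcommand{\dph}{\frac{\d x\,\d\eta}{(2\pi)^d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
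\newenvironment{thmlist}{\begin{enumerate}[label=\roman*{\rm)},leftmargin=1.8em]}{\end{enumerate}}
\newenvironment{alphlist}{\begin{enumerate}[label={\rm\alph*)},leftmargin=1.8em]}{\end{enumerate}}

\begin{document}

\title[Sharp phase-space bounds and bound states]{Sharp phase-space bounds and the number of bound states for Schr\"odinger type operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all functions $F$ such that, for every kinetic energy $T$ and every potential, the trace of $F$ of the Birman--Schwinger operator is at most the corresponding phase-space integral. This yields a bound on the number of bound states of $T(p)+V$ which improves the one of Hoang, Hundertmark, Richter and Vugalter and lowers the best known constant in the Cwikel--Lieb--Rozenblum inequality in every dimension. A second argument lowers it further for the Laplacian: in three dimensions Lieb's factor $6.869$ becomes $6.089$. We also characterize the symbols for which every attractive potential binds.
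\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction: phase-space bounds and the number of bound states}\label{sec:intro}

The subject of this paper is the number $N(T(p)+V)$ of negative bound states of
\[
 T(p)+V \qquad\text{on } L^2(\R^d).
\]
Here $p=-i\nabla$, the symbol $T:\R^d\to[0,\infty)$ is measurable, and $V=V_+-V_-$ is a real potential. Precise definitions are in Section~\ref{sec:setup}. For the Laplacian in $d\ge3$, the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cwikel,Lieb76,Lieb80,Rozenblum} reads
\begin{equation}\label{eq:CLR}
 N(p^2+V)\le C_d\,\Lcl\int V_-^{d/2}\,\d x,\qquad \Lcl=\frac{|B_1^d|}{(2\pi)^d},
\end{equation}
with $B_1^d$ the unit ball. The optimal factor $C_d$ is not known in any dimension.

Hoang, Hundertmark, Richter and Vugalter \cite{HHRV} extended \eqref{eq:CLR} to arbitrary symbols. In terms of $z=\alpha^{-2}$, where $\alpha$ is their parameter, they proved
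\begin{equation}\label{eq:HHRV}
 N(T(p)+V)\le\frac1{(\sqrt z-4)^2}\iint_{T(\eta)<zV_-(x)}\frac{zV_-(x)}{T(\eta)}\,\dph,\qquad z>16 .
\end{equation}
Under additional assumptions on $T$, they also showed that this bound is non-trivial exactly when there are no weakly coupled bound states. For the Laplacian, \eqref{eq:HHRV} gives $C_3\le81$.

The proof of \eqref{eq:HHRV} follows Cwikel and splits $V_-^{1/2}T(p)^{-1/2}$ into a bounded and a Hilbert--Schmidt part. Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV} found much better splittings. For general $T$ they obtained, with $t=zV_-(x)/T(\eta)$,
\begin{equation}\label{eq:HKRV}
 N(T(p)+V)\le\frac1{(\sqrt z-1)^2}\iint_{t>1}\Big(t+\frac1t-2\Big)\dph,\qquad z>1 .
\end{equation}
Carvalho Corso and Ried \cite{CR} then computed the best constants which this method can give for homogeneous symbols. To our knowledge, these are the best published bounds on $C_d$ for $d\ge5$. For $d=3,4$ the record is still held by Lieb's bounds from 1976, which rest on a path integral and are not available for general $T$.

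Instead of splitting the operator, we \emph{deform} the kinetic and the potential energy together until the problem becomes trivial, and we control the motion of the Birman--Schwinger eigenvalues on the way. This singles out the function
\begin{equation}\label{eq:Phi}
 \Phi(\lambda)\coloneqq\Big(\lambda-\frac1\lambda-2\ln\lambda\Big)\id_{\{\lambda>1\}} .
\end{equation}
It is $C^1$ and non-decreasing, with $\Phi'(\lambda)=(1-1/\lambda)_+^2$. Our first theorem is the resulting bound.

\begin{theorem}[Quantitative bound]\label{thm:count}
Let $T:\R^d\to[0,\infty)$ and $V:\R^d\to\R$ be measurable. Then, for every $z>1$,
\begin{equation}\label{eq:count}
 N(T(p)+V)\le\frac1{\Phi(z)}\iint\Phi\Big(\frac{zV_-(x)}{T(\eta)}\Big)\dph .
\end{equation}
\end{theorem}

\begin{remarks}
\begin{thmlist}
\item For $t\ge1$ one has $\Phi(t)\le t+t^{-1}-2\le t$. Moreover $\Phi(z)>(\sqrt z-1)^2$ for $z\ge5$, since this holds at $z=5$ and the difference increases for $z\ge4$. So, for all $T$ and $V$, the bound \eqref{eq:count} improves \eqref{eq:HHRV} for every admissible $z$, and \eqref{eq:HKRV} for every $z\ge5$.
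\item Although it uses nothing about $T$, Theorem~\ref{thm:count} gives $C_3\le6.365$ and $C_4\le5.271$, where Lieb has $6.869$ and $6.034$. It also improves the constants of \cite{CR} in all dimensions, see Section~\ref{sec:applications}.
\end{thmlist}
\end{remarks}

Behind Theorem~\ref{thm:count} is a trace inequality with constant one. For $T>0$ and $U\ge0$ let $K=T(p)^{-1/2}U\,T(p)^{-1/2}$ be the Birman--Schwinger operator. We can describe all inequalities of this kind.

\begin{theorem}[Sharp trace inequality]\label{thm:trace}
Let $d\ge1$ and let $F:[0,\infty)\to[0,\infty)$ be continuous with $F(0)=0$. The following are equivalent.
\begin{alphlist}
\item For all measurable $T:\R^d\to(0,\infty)$ and $U:\R^d\to[0,\infty)$ for which $K$ is compact,
\begin{equation}\label{eq:trace}
 \tr F(K)\le\iint F\Big(\frac{U(x)}{T(\eta)}\Big)\dph .
\end{equation}
\item The function $f(y)=F(e^y)$ satisfies $f''''\ge f''$ in the sense of distributions.
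\item $F(\lambda)=b\lambda+\int_0^\infty\Phi(\lambda/a)\,\d\mu(a)$ for some $b\ge0$ and some measure $\mu\ge0$.
\end{alphlist}
If $F\ne0$, the constant one in \eqref{eq:trace} cannot be lowered.
\end{theorem}

\begin{remarks}
\begin{thmlist}
\item For $F(\lambda)=\lambda^q$, condition b) means $q\ge1$, and \eqref{eq:trace} is the Kato--Seiler--Simon inequality \cite{SS}. Lieb \cite{Lieb80} proved \eqref{eq:trace} for $T(\eta)=\eta^2$ and mixtures of the functions with $F'(\lambda)=e^{-a/\lambda}$. These satisfy b), so his inequality holds for every symbol.
\item Each admissible $F$ with $F(1)>0$ gives a bound on $N(T(p)+V)$, with integrand $F(V_-/T)/F(1)$. By c), this bound is at least the infimum of \eqref{eq:count} over $z$. In this sense Theorem~\ref{thm:count} is the best that inequalities of the form \eqref{eq:trace} can give.
\item A condition of fourth order is known in the additive setting. Hein\"avaara \cite{Heinavaara} showed that classical convolution dominates free convolution on functions with $f''''\ge0$. For such $f$ and Hermitian matrices $A,B$ with spectral projections $P_i,Q_j$ and eigenvalues $a_i,b_j$, Kumar and Meka \cite[Theorem 9]{KM} proved $\tr f(A+B)\le\sum_{i,j}f(a_i+b_j)\tr P_iQ_j$. Lemma~\ref{lem:matrix} below is a multiplicative counterpart of their inequality, and we claim no priority for the fourth-order phenomenon. Our proofs do not use these results.
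\end{thmlist}
\end{remarks}

For the Laplacian one can leave the class of Theorem~\ref{thm:trace}. The function
\[
 \Psi(\lambda)\coloneqq(\lambda-1-\ln\lambda)\id_{\{\lambda>1\}}
\]
violates b), and yet we have

\begin{theorem}[The Laplacian]\label{thm:laplace}
Let $d\ge3$, $0\le U\in L^{d/2}(\R^d)$ and $K=|p|^{-1}U|p|^{-1}$. Then $z\mapsto z^{-d/2}\tr\Psi(zK)$ is non-decreasing on $(0,\infty)$, and
\begin{equation}\label{eq:laplace}
 \tr\Psi(K)\le\iint\Psi\Big(\frac{U(x)}{\eta^2}\Big)\dph=\frac4{d(d-2)}\Lcl\int U^{d/2}\,\d x .
\end{equation}
Consequently, the CLR inequality \eqref{eq:CLR} holds with the factor
\begin{equation}\label{eq:Dd}
 D_d\coloneqq\frac4{d(d-2)}\,\inf_{z>1}\frac{z^{d/2}}{z-1-\ln z}.
\end{equation}
In particular $D_3\le6.089$, $D_4\le4.911$ and $\limsup_{d\to\infty}D_d\le e^2/2$.
\end{theorem}

\begin{remarks}
\begin{thmlist}
\item The model for this theorem is Stubbe's monotonicity of $\hbar^d\tr(\hbar^2p^2+V)_-^2$ in $\hbar$, see \cite{Stubbe}, which comes from the sum rule of Harrell and Stubbe \cite{HS}. Related sum rules for second order perturbation theory are in \cite{Stubbe26}. For Birman--Schwinger eigenvalues the sum rule carries unknown weights. The new step is a deformation along which these weights integrate out.
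\item We do not obtain the sharp CLR constant. Sobolev's inequality shows $C_3\ge8/\sqrt3\approx4.619$, and this value is conjectured to be optimal \cite{LT,GGM}. We have not been able to prove this. It cannot follow from a bound of the form \eqref{eq:count} valid for all symbols and dimensions, whatever the integrand, see Section~\ref{sec:power}.
\end{thmlist}
\end{remarks}

Our last result concerns the opposite regime. It settles, with no assumption on $T$, when every attractive potential binds. We write $B_r(\xi)$ for the ball of radius $r$ around $\xi$.

\begin{theorem}[Weakly coupled bound states]\label{thm:weak}
Let $T:\R^d\to[0,\infty)$ be measurable. Then $N(T(p)+V)\ge1$ for every measurable $V\le0$ which is not zero almost everywhere if and only if
\begin{equation}\label{eq:thick}
 \sup_{\xi\in\R^d}\int_{B_1(\xi)}\frac{\d\eta}{T(\eta)}=\infty .
\end{equation}
\end{theorem}

\begin{remarks}
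\begin{thmlist}
\item When $1/T$ fails to be locally integrable, existence is due to \cite{HHRV}, and we use a variant of their trial function. Their results on sign changing potentials are not revisited here.
\item Suppose that $1/T$ is integrable over $\{T<u_0\}\setminus B_R(0)$ for some $u_0,R>0$. If \eqref{eq:thick} fails, then $1/T$ is integrable over $\{T<u_0\}$, so \eqref{eq:count} is finite for all integrable $V_-\le u_0/z$. Thus Theorems~\ref{thm:count} and \ref{thm:weak} are complementary for such $T$. This is the dichotomy of \cite{HHRV} without any hypothesis on the zero set of $T$.
\end{thmlist}
\end{remarks}

The paper proceeds as follows. Section~\ref{sec:setup} fixes the definitions and Section~\ref{sec:applications} evaluates the bounds. The deformation is first carried out for matrices in Section~\ref{sec:model}. Theorems~\ref{thm:count} and \ref{thm:trace} are proved in Section~\ref{sec:general}, Theorem~\ref{thm:laplace} in Section~\ref{sec:laplace}, and Theorem~\ref{thm:weak} in Section~\ref{sec:weak}. The appendix contains the integral representation used in Theorem~\ref{thm:trace}.

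\section{Counting bound states: the general setup}\label{sec:setup}

Inner products are linear in the second entry and $\widehat u(\eta)=(2\pi)^{-d/2}\int e^{-i\eta\cdot x}u(x)\,\d x$. Put
\[
 \ft[u]\coloneqq\int T|\widehat u|^2\,\d\eta,\qquad\calQ(T)\coloneqq\{u\in L^2(\R^d):\ft[u]<\infty\}.
\]
We define $N(T(p)+V)$ as the supremum of the dimensions of all subspaces of $\calQ(T)$ on which
\[
 \ft[u]+\int V_+|u|^2\,\d x<\int V_-|u|^2\,\d x\qquad\text{for all }u\ne0 .
\]
If $V$ is relatively form compact with respect to $T(p)$, as in \cite{HHRV}, this is the number of negative eigenvalues, by the variational principle. In \eqref{eq:count} we use the conventions $0/0=0$, $v/0=\infty$ for $v>0$, and $\Phi(\infty)=\infty$.

If $T>0$ almost everywhere and $U\ge0$, let
\begin{equation}\label{eq:maxmin}
 \lambda_n(T,U)\coloneqq\sup_{\substack{L\subset\calQ(T)\\ \dim L=n}}\ \inf_{0\ne u\in L}\frac{\int U|u|^2\,\d x}{\ft[u]}\in[0,\infty].
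\end{equation}
We say that $K$ is compact if $A=U^{1/2}T(p)^{-1/2}$ extends to a compact operator, and then $K=A^*A$. In this case the $\lambda_n(T,U)$ are the eigenvalues of $K$ in decreasing order, because $T(p)^{1/2}\calQ(T)$ is dense in $L^2$. Finally, for sets $X,Y\subset\R^d$ of finite measure, reading off the kernel gives
\begin{equation}\label{eq:HS}
 \|\id_X(x)\id_Y(p)\|_{\HS}^2=(2\pi)^{-d}|X||Y| .
\end{equation}

\section{Applications}\label{sec:applications}

\subsection{Fractional Laplacians and the CLR constant}\label{sec:power}

\begin{corollary}\label{cor:power}
Let $\kappa>1$ and assume $(2\pi)^{-d}|\{T<u\}|\le Lu^\kappa$ for all $u>0$. Then
\[
 N(T(p)+V)\le C(\kappa)\,L\int V_-^\kappa\,\d x,\qquad C(\kappa)\coloneqq\frac2{\kappa(\kappa^2-1)}\inf_{z>1}\frac{z^\kappa}{\Phi(z)} .
\]
This applies to $T(p)=|p|^\gamma$, $0<\gamma<d$, with $\kappa=d/\gamma$ and $L=\Lcl$.
\end{corollary}

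\begin{proof}
For $v\ge0$,
\[
 \int\Phi\Big(\frac v{T(\eta)}\Big)\frac{\d\eta}{(2\pi)^d}
 =\int_1^\infty\Phi'(\lambda)\frac{|\{T<v/\lambda\}|}{(2\pi)^d}\,\d\lambda
 \le Lv^\kappa\int_1^\infty\Big(1-\frac1\lambda\Big)^2\frac{\d\lambda}{\lambda^\kappa}
 =\frac{2Lv^\kappa}{\kappa(\kappa^2-1)} .
\]
Insert this into \eqref{eq:count} with $v=zV_-(x)$.
\end{proof}

The table compares the factors in front of the semi-classical constant. For the Laplacian $2\kappa=d$. Lieb's values are quoted from \cite{HKRV}. Ours are rounded up and come from the indicated choices of $z$.

\begin{center}
\begin{tabular}{l|cccccc}
$2\kappa$&$3$&$4$&$5$&$6$&$7$&$\to\infty$\\\hline
Lieb, $T(p)=p^2$&$6.869$&$6.034$&$5.967$&$6.075$&$6.245$&$\infty$\\
\cite{CR}, $T(p)=|p|^\gamma$&$7.517$&$6.283$&$5.888$&$5.703$&$5.600$&$5.343$\\\hline
$C(\kappa)$, general $T$&$6.365$&$5.271$&$4.928$&$4.769$&$4.681$&$4.464$\\
\quad with $z=$&$10.5$&$5$&$3.5$&$2.8$&$2.4$&$e^{3/\kappa}$\\\hline
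$D_d$, $T(p)=p^2$&$6.089$&$4.911$&$4.511$&$4.308$&$4.186$&$3.695$\\
\quad with $z=$&$6.7$&$3.5$&$2.6$&$2.15$&$1.9$&$e^{2/\kappa}$
\end{tabular}
\end{center}

Since $\Phi(e^y)\ge y^3/3$ and $\Psi(e^y)\ge y^2/2$ for $y\ge0$, the choices in the last column give
\begin{equation}\label{eq:simple}
 C(\kappa)\le\frac{2e^3}9\,\frac{\kappa^2}{\kappa^2-1},\qquad D_d\le\frac{e^2}2\,\frac d{d-2}.
\end{equation}
The first bound is below $5.32$ for all $\kappa\ge5/2$, whereas the constants of \cite{CR} decrease to $5.3428\ldots$ as $\kappa\to\infty$. So the improvement persists in all dimensions. For the operator $|p|+V$ on $\R^3$, where $\kappa=3$, the factor drops from $5.703$ to $4.769$.

There is limited room for improving $C(\kappa)$. Take $d=1$ and $\gamma=1/\kappa$. The sharp fractional Sobolev inequality \cite{Lieb83} on $\R$ has the constant $S=(2\pi)^\gamma\,\Gamma(\frac{1+\gamma}2)/\Gamma(\frac{1-\gamma}2)$. Hence there are potentials with a bound state and with $\int V_-^\kappa$ arbitrarily close to $S^\kappa$. As $L^{\mathrm{cl}}_1=1/\pi$, the factor in Corollary~\ref{cor:power} cannot be smaller than $\pi S^{-\kappa}$. For $\kappa=3/2$ this is $5.475\ldots$. Thus $C(3/2)$ is within $17\%$ of the best factor valid for all symbols and dimensions, and that factor is larger than $8/\sqrt3$.

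\subsection{Inhomogeneous and discrete kinetic energies}
Since $\Phi(t)\le t\id_{\{t>1\}}$, the bound \eqref{eq:HHRV} holds for all $z>1$ with $(\sqrt z-4)^{-2}$ replaced by $1/\Phi(z)$. The same replacement can therefore be made in the bounds which \cite{HHRV} deduces from it for relativistic one-particle and pair operators. The proof of Theorem~\ref{thm:count} uses only the unitarity of the Fourier transform and \eqref{eq:HS}. So the theorem also holds on $\ell^2(\Z^d)$, with a sum over $x\in\Z^d$ and an integral over $\eta\in[-\pi,\pi)^d$.

\section{The trace inequality: a simple model case}\label{sec:model}

The whole mechanism is visible for matrices. We raise both $T$ and $U$ to a common floor $s$. For small $s$ nothing changes, and for large $s$ the Birman--Schwinger matrix is the identity.

\begin{lemma}\label{lem:matrix}
Let $U=\sum_iv_iP_i$ and $T=\sum_jt_jQ_j$, where $v_i,t_j>0$ and $(P_i)$, $(Q_j)$ are two resolutions of the identity into orthogonal projections on a finite dimensional Hilbert space. Then
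\[
 \tr\Phi\big(T^{-1/2}UT^{-1/2}\big)\le\sum_{i,j}\Phi(v_i/t_j)\tr P_iQ_j .
\]
\end{lemma}

\begin{proof}
For $s>0$ put
\[
 U_s=\sum_i\max(v_i,s)P_i,\qquad T_s=\sum_j\max(t_j,s)Q_j,\qquad K_s=T_s^{-1/2}U_sT_s^{-1/2},
\]
and $h(s)=\tr\Phi(K_s)$. The function $h$ is continuous and piecewise $C^1$. It equals the left hand side of the claim for small $s$, and it vanishes for large $s$.

Let $s$ be different from all $v_i$ and $t_j$, and set $P=\sum_{v_i<s}P_i$ and $Q=\sum_{t_j<s}Q_j$. Then $\partial_sU_s=P$, $T_sQ=sQ$ and $\partial_sT_s^{-1/2}=-\frac1{2s}QT_s^{-1/2}$. Hence
\[
 \partial_sK_s=-\frac1{2s}(QK_s+K_sQ)+T_s^{-1/2}PT_s^{-1/2}.
\]
The last term is non-negative, and so is $\Phi'(K_s)$. Moreover,
\[
 \lambda\Phi'(\lambda)=\frac{(\lambda-1)_+^2}\lambda\le\lambda+\frac1\lambda-2\eqqcolon\theta(\lambda)\qquad\text{for all }\lambda>0 .
\]
Therefore
\[
 -sh'(s)=-s\tr\big(\Phi'(K_s)\partial_sK_s\big)\le\tr\big(QK_s\Phi'(K_s)\big)\le\tr\big(Q\,\theta(K_s)\big).
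\]
The right hand side can be computed exactly, because $T_s$ is the scalar $s$ on the range of $Q$. Indeed, $\tr QK_s=s^{-1}\tr QU_s$ and $\tr QK_s^{-1}=s\tr QU_s^{-1}$. As $\theta(1)=0$, we get
\[
 -sh'(s)\le\tr\big(Q\,\theta(U_s/s)\big)=\sum_{i,j}\id_{\{t_j<s<v_i\}}\,\theta(v_i/s)\tr P_iQ_j .
\]
Now integrate with respect to $\d s/s$ and use that, for $t<v$,
\[
 \int_t^v\theta(v/s)\frac{\d s}s=\int_1^{v/t}\theta(\lambda)\frac{\d\lambda}\lambda=\Phi(v/t).\qedhere
\]
\end{proof}

\section{The trace inequality: proof of the general case}\label{sec:general}

\subsection{Proof of Theorem \ref{thm:count}}

\begin{proposition}\label{prop:Phi}
If $T>0$ almost everywhere and $U\ge0$, then
\[
 \sum_n\Phi\big(\lambda_n(T,U)\big)\le\iint\Phi\Big(\frac{U(x)}{T(\eta)}\Big)\dph .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: simple functions.} Let $f=\sum_if_i\id_{X_i}$ and $g=\sum_jg_j\id_{Y_j}$ be finite sums with positive coefficients, each over disjoint sets of finite measure. We show that the singular values $s_n$ of $A=f(x)g(p)$ satisfy
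\begin{equation}\label{eq:simplecase}
 \sum_n\Phi\big(s_n(A)^2\big)\le\iint\Phi\big(f(x)^2g(\eta)^2\big)\dph .
\end{equation}
Choose projections $P_i\le\id_{X_i}(x)$ and $Q_j\le\id_{Y_j}(p)$ of finite rank, and let $A'=\sum_{i,j}f_ig_jP_iQ_j$. On the finite dimensional space spanned by their ranges, apply Lemma~\ref{lem:matrix} to the matrices
\[
 \sum_if_i^2P_i+\veps\Big(1-\sum_iP_i\Big)\qquad\text{and}\qquad\Big(\sum_jg_j^2Q_j+\veps\Big(1-\sum_jQ_j\Big)\Big)^{-1}
\]
in the roles of $U$ and $T$. Since $\Phi$ vanishes near zero, the limit $\veps\to0$ and \eqref{eq:HS} give
\[
 \sum_n\Phi\big(s_n(A')^2\big)\le\sum_{i,j}\Phi(f_i^2g_j^2)\|P_iQ_j\|_{\HS}^2\le\sum_{i,j}\Phi(f_i^2g_j^2)\frac{|X_i||Y_j|}{(2\pi)^d}.
\]
As $P_i$ and $Q_j$ increase strongly to $\id_{X_i}(x)$ and $\id_{Y_j}(p)$, we have $A'\to A$ in Hilbert--Schmidt norm. Fatou's lemma yields \eqref{eq:simplecase}.

\emph{Step 2: approximation.} Take functions $f^{(k)}\uparrow U^{1/2}$ and $g^{(k)}\uparrow T^{-1/2}$ as in Step~1, and put $A_k=f^{(k)}(x)g^{(k)}(p)$. By \eqref{eq:simplecase}, the monotonicity of $\Phi$ and Fatou's lemma, it suffices to prove
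\begin{equation}\label{eq:lsc}
 \lambda_n(T,U)\le\liminf_{k\to\infty}s_n(A_k)^2\qquad\text{for each }n .
\end{equation}
Let $\lambda<\lambda_n(T,U)$. There is an $n$-dimensional space $L\subset\calQ(T)$ such that $\int U|u|^2>\lambda\ft[u]$ for $0\ne u\in L$. By monotone convergence and compactness of the unit sphere of $L$, there is an $m$ with $\|f^{(m)}u\|^2>\lambda\ft[u]$ for all $0\ne u\in L$. For $u\in L$ and $v=T(p)^{1/2}u$, dominated convergence gives $g^{(k)}(p)v\to u$ in $L^2$. Since $f^{(m)}$ is bounded and $L$ has finite dimension, for all large $k$ we have
\[
 \|A_kv\|^2\ge\|f^{(m)}g^{(k)}(p)v\|^2\ge\lambda\|v\|^2\qquad\text{for all }v\in T(p)^{1/2}L .
\]
Hence $s_n(A_k)^2\ge\lambda$, which proves \eqref{eq:lsc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
If $V_-=0$ almost everywhere, there is nothing to prove. Otherwise we may assume $T>0$ almost everywhere, or else the right hand side of \eqref{eq:count} is infinite. If $N(T(p)+V)\ge n$, then $\lambda_j(T,zV_-)\ge z$ for $j=1,\dots,n$. So Proposition~\ref{prop:Phi} with $U=zV_-$ bounds $n\Phi(z)$ by the integral in \eqref{eq:count}.
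\end{proof}

\subsection{Proof of Theorem \ref{thm:trace}}

That b) implies c) is Lemma~\ref{lem:cone} in the appendix.

To see that c) implies a), apply Proposition~\ref{prop:Phi} to $U/a$ and integrate with respect to $\mu$. The linear term is covered by Fatou's lemma, since $a\Phi(\lambda/a)\le\lambda$ and $a\Phi(\lambda/a)\to\lambda$ as $a\to0$.

It remains to show that a) implies b). We embed a $2\times2$ example in $L^2(\R^d)$.

\emph{Step 1: the example.} The operators $\sigma=\sgn\sin(\pi x_1)$ and $\tau=\sgn\sin(p_1)$ are self-adjoint and unitary. Multiplication by $e^{i\pi x_1}$ shifts $p_1$ by $\pi$, so it anticommutes with $\tau$. The Fourier series of $\sigma$ contains only odd powers of $e^{i\pi x_1}$. Hence $\sigma\tau=-\tau\sigma$, and $\sigma,\tau$ generate a copy $\mathcal M$ of the $2\times2$ matrices. Fix $c,\alpha,\beta\in\R$. As a $2\times2$ matrix,
\[
 K_0=e^{-\beta\tau/2}e^{c+\alpha\sigma}e^{-\beta\tau/2}
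\]
has determinant $e^{2c}$ and trace $2e^c\cosh\alpha\cosh\beta$. Its eigenvalues are thus $e^{c\pm r}$, where $\cosh r=\cosh\alpha\cosh\beta$.

For $R\in\N$ let $X=[0,2R)^d$, $Y=[0,2\pi R)^d$, $P=\id_X(x)$, $Q=\id_Y(p)$ and $E=PQ$. Put $n_R=\|E\|_{\HS}^2=2^dR^{2d}$. We take $U=Pe^{c+\alpha\sigma}$ and $T(p)^{-1}=Qe^{-\beta\tau}$. The Birman--Schwinger operator is then $K_R=e^{-\beta\tau/2}E^*e^{c+\alpha\sigma}Ee^{-\beta\tau/2}$, and \eqref{eq:trace} reads
\begin{equation}\label{eq:example}
 \tr F(K_R)\le\frac{n_R}4\sum_{\pm,\pm}f(c\pm\alpha\pm\beta).
\end{equation}
This symbol is infinite outside $Y$, but a) still implies \eqref{eq:example}. Indeed, as $F$ is continuous and $F(0)=0$, we can give $1/T$ positive values outside $Y$ which vanish at infinity and are so small that both their supremum and their contribution to the phase-space integral are as small as we like. Then the eigenvalues converge, and Fatou's lemma applies.

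\emph{Step 2: the limit $R\to\infty$.} Write $A\approx B$ if $\|A-B\|_{\HS}=o(R^d)$. Let $h$ be the symbol of $Q$ or of $Q\tau$, and $\check h$ its inverse Fourier transform. Then $\|h\|_2^2=(2\pi R)^d$ and $\|h(\cdot+\zeta)-h\|_2^2\le C|\zeta|R^d$. Averaging over $|\zeta|\le R^{-1/2}$ and using Plancherel's theorem gives $\int_{|y|>\sqrt R}|\check h(y)|^2\,\d y\le CR^{d-1/2}$. Therefore
\[
 \|[P,h(p)]\|_{\HS}^2=(2\pi)^{-d}\int|\check h(y)|^2\,|X\triangle(X+y)|\,\d y\le CR^{2d-1/2}.
\]
So $[P,Q]\approx0$ and $[P,Q\tau]\approx0$. In the same way $[Q,P\sigma]\approx0$. It follows that $E\approx E^*\approx E^2$ and $EB\approx BE$ for every $B\in\mathcal M$. Hence $K_R^m\approx EK_0^m$ for $m\ge1$, and
\[
 \tr K_R^m=\la K_R,K_R^{m-1}\ra_{\HS}=\la E,EK_0^m\ra_{\HS}+o(n_R)\qquad\text{for }m\ge2 .
\]
Each $B\in\{\sigma,\tau,\sigma\tau\}$ anticommutes with one of $\sigma,\tau$. Conjugating by that operator shows $\la E,EB\ra_{\HS}=-\la E,EB\ra_{\HS}+o(n_R)$. Thus $n_R^{-1}\la E,EB\ra_{\HS}$ converges to the normalized matrix trace of $B$ for all $B\in\mathcal M$. We conclude that
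\[
 \lim_{R\to\infty}n_R^{-1}\tr\varphi(K_R)=\tfrac12\big(\varphi(e^{c+r})+\varphi(e^{c-r})\big)
\]
for $\varphi(\lambda)=\lambda^m$, $m\ge2$. Since the $K_R$ are uniformly bounded, the Weierstrass theorem extends this to all continuous $\varphi$ which vanish near zero. Choose such a $\varphi\le F$ which agrees with $F$ at $e^{c\pm r}$. Then \eqref{eq:example} gives
\begin{equation}\label{eq:twobytwo}
 \tfrac12\big(f(c+r)+f(c-r)\big)\le\tfrac14\sum_{\pm,\pm}f(c\pm\alpha\pm\beta).
\end{equation}
For $\alpha=\beta=0$ both sides equal $f(c)$. So the same argument shows that the constant one in \eqref{eq:trace} cannot be lowered if $F\ne0$.

\emph{Step 3: expansion.} As \eqref{eq:twobytwo} holds for all $c$, it is preserved when $f$ is mollified. So we may assume that $f$ is smooth. For $\alpha=\beta\to0$ we have $r^2=2\alpha^2+\frac13\alpha^4+O(\alpha^6)$. The right hand side of \eqref{eq:twobytwo} minus the left hand side then equals
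\[
 \tfrac16\big(f''''(c)-f''(c)\big)\alpha^4+O(\alpha^6).
\]
This proves b).\qed

\section{Quantitative bounds for the Laplacian}\label{sec:laplace}

\subsection{Two sum rules}

We begin with an abstract form of the argument of Harrell and Stubbe \cite{HS}.

\begin{lemma}\label{lem:sumrule}
Let $Z$ and $A$ be bounded self-adjoint operators. Suppose that $Z$ has orthonormal eigenvectors $e_1,\dots,e_N$ with eigenvalues $\nu_j>0$, and that $Z\le0$ on their orthogonal complement. Let $a_j\in\R$, put $\xi_j=(A-a_j)e_j$, and assume that $(\nu_j-Z)y_j=\xi_j$ for some vectors $y_j$. Then each $\la y_j,\xi_j\ra$ is real, and
\[
 \sum_j\nu_j^2\la y_j,\xi_j\ra\le\sum_j\nu_j\|\xi_j\|^2 .
\]
\end{lemma}

\begin{proof}
Let $A_{kj}=\la e_k,Ae_j\ra$, and let $\xi_j^\perp$ be the part of $\xi_j$ orthogonal to $e_1,\dots,e_N$. The equation for $y_j$ forces $\la e_k,\xi_j\ra=0$ whenever $\nu_k=\nu_j$. Hence
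\[
 \la y_j,\xi_j\ra=\sum_{k:\,\nu_k\ne\nu_j}\frac{|A_{kj}|^2}{\nu_j-\nu_k}+\la\xi_j^\perp,(\nu_j-Z)^{-1}\xi_j^\perp\ra ,
\]
and the last term is at most $\|\xi_j^\perp\|^2/\nu_j$. Multiply by $\nu_j^2$ and sum over $j$. By the symmetry $|A_{kj}|=|A_{jk}|$,
\[
 \sum_{\nu_k\ne\nu_j}\frac{\nu_j^2|A_{kj}|^2}{\nu_j-\nu_k}=\sum_{\nu_k\ne\nu_j}\frac{\nu_j+\nu_k}2|A_{kj}|^2=\sum_j\nu_j\big(\|\xi_j\|^2-\|\xi_j^\perp\|^2\big).\qedhere
\]
\end{proof}

Now let $d\ge3$ and $0\le U\in C_c^\infty(\R^d)$. Denote the eigenvalues of $K=|p|^{-1}U|p|^{-1}$ by $\lambda_1\ge\lambda_2\ge\dots$, and let $N=N(p^2-U)=\#\{n:\lambda_n>1\}$, which is finite. This time we deform by adding the same constant $s>0$ to $p^2$ and to $U$. Put
\[
 w=(p^2+s)^{-1},\qquad Z=w^{1/2}Uw^{1/2}-p^2w .
\]
The operator $Z$ is bounded, self-adjoint and real analytic in $s$. It is a compact perturbation of $-p^2w\le0$, so its positive spectrum is discrete. For $e=w^{-1/2}u$ with $u\in H^1$,
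\begin{equation}\label{eq:quotient}
 \frac{\la e,Ze\ra}{\|e\|^2}=\frac{\int U|u|^2-\|\nabla u\|^2}{\|\nabla u\|^2+s\|u\|^2}.
\end{equation}
By the max-min principle, $Z$ thus has exactly $N$ positive eigenvalues $\nu_j$ for every $s>0$, and $\nu_j\le\|U\|_\infty/s$. In decreasing order they satisfy $\nu_j\to\lambda_j-1$ as $s\to0$. Indeed, $\nu_j\le\lambda_j-1$ by \eqref{eq:quotient} and \eqref{eq:maxmin}, and \eqref{eq:quotient} converges uniformly on each finite dimensional trial space.

Locally in $s$ we can label the $\nu_j$, and choose orthonormal eigenvectors $e_j$, so that they are real analytic in $s$, see \cite[Chapter VII, \S3]{Kato}. The functions $u_j=w^{1/2}e_j$ are then analytic with values in $H^1$ and solve
\begin{equation}\label{eq:eigen}
 \big((1+\nu_j)p^2+s\nu_j-U\big)u_j=0 .
\end{equation}
Thus $\widehat u_j=((1+\nu_j)\eta^2+s\nu_j)^{-1}\widehat{Uu_j}$. As $U$ has compact support, this shows $x_lu_j\in H^2$ for $l=1,\dots,d$. We will use that, for $v\in H^1$,
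\begin{equation}\label{eq:conj}
 (\nu_j-Z)w^{-1/2}v=w^{1/2}\big((1+\nu_j)p^2+s\nu_j-U\big)v .
\end{equation}
Finally, let $Z_+$ be the positive part of $Z$, and set
\[
 m(s)=\sum_j\nu_j,\qquad\psi(s)=\sum_j\Psi(1+\nu_j).
\]

\begin{lemma}\label{lem:flow}
For all $s>0$,
\[
 m'=-\tr(wZ_+),\qquad m''\le2\tr(w^2Z_+),\qquad-\frac d2\,\psi'\le2\tr(p^2w^2Z_+).
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:eigen} in $s$ and using \eqref{eq:conj} gives
\[
 (\nu_j-Z)w^{-1/2}u_j'=-(\nu_j'+\nu_jw)e_j .
\]
Pairing with $e_j$, we find
\begin{equation}\label{eq:nuprime}
 \nu_j'=-\nu_ja_j,\qquad a_j\coloneqq\la e_j,we_j\ra=\|u_j\|^2 .
\end{equation}
This is the first claim. It also shows that $y_j=-\nu_j^{-1}w^{-1/2}u_j'$ solves $(\nu_j-Z)y_j=\xi_j$ with $\xi_j=(w-a_j)e_j$. Differentiating the normalization $\|\nabla u_j\|^2+s\|u_j\|^2=1$ gives $2\nu_j\re\la y_j,e_j\ra=a_j$. Hence
\[
 a_j'=2\re\la u_j',u_j\ra=-2\nu_j\re\la y_j,we_j\ra=-2\nu_j\la y_j,\xi_j\ra-a_j^2 ,
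\]
and so $\nu_j''=2\nu_ja_j^2+2\nu_j^2\la y_j,\xi_j\ra$. Lemma~\ref{lem:sumrule} with $A=w$ yields the second claim,
\[
 m''\le2\sum_j\nu_j\big(a_j^2+\|\xi_j\|^2\big)=2\sum_j\nu_j\|we_j\|^2 .
\]

For the third claim fix $l$. By \eqref{eq:eigen}, \eqref{eq:conj} and $[p^2,x_l]=-2ip_l$, the vectors
\[
 \widetilde y_j=\frac i{2(1+\nu_j)}\,w^{-1/2}x_lu_j
\]
solve $(\nu_j-Z)\widetilde y_j=p_lwe_j$. An integration by parts gives
\[
 \re\la\widetilde y_j,p_lwe_j\ra=-\frac{\re\la x_lu_j,\partial_lu_j\ra}{2(1+\nu_j)}=\frac{\|u_j\|^2}{4(1+\nu_j)} .
\]
Apply Lemma~\ref{lem:sumrule} with $A=p_lw$ and no shift, and sum over $l$. This gives
\[
 \frac d4\sum_j\frac{\nu_j^2}{1+\nu_j}\|u_j\|^2\le\tr(p^2w^2Z_+).
\]
By \eqref{eq:nuprime} and $\Psi'(1+\nu)=\nu/(1+\nu)$, the sum on the left equals $-\psi'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:laplace}}

First let $0\le U\in C_c^\infty(\R^d)$. Since $p^2w^2=w-sw^2$, Lemma~\ref{lem:flow} gives
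\[
 -\frac d2\psi'\le2\tr(wZ_+)-2s\tr(w^2Z_+)\le-2m'-sm''=-(m+sm')' .
\]
So $m+sm'-\frac d2\psi$ is non-increasing in $s$. It tends to zero as $s\to\infty$, because $0\le\psi\le m$, $0\le-sm'\le m$ and $m\to0$. It is therefore non-negative, and hence $\frac d2\psi\le m$. Letting $s\to0$, we arrive at the universal inequality
\begin{equation}\label{eq:universal}
 \frac d2\sum_{\lambda_n>1}(\lambda_n-1-\ln\lambda_n)\le\sum_{\lambda_n>1}(\lambda_n-1).
\end{equation}

The function $S(z)=\tr\Psi(zK)$ is $C^1$, and $zS'(z)=\sum_n(z\lambda_n-1)_+$. Thus \eqref{eq:universal} for the potential $zU$ says $zS'(z)\ge\frac d2S(z)$, that is, $z^{-d/2}S(z)$ is non-decreasing. To find its limit, write
\[
 S(z)=\int_1^\infty\Big(1-\frac1\lambda\Big)N\Big(p^2-\frac z\lambda U\Big)\d\lambda .
\]
Weyl's law \cite[Section XIII.15]{RS} states that $t^{-d/2}N(p^2-tU)\to\Lcl\int U^{d/2}$ as $t\to\infty$. By Corollary~\ref{cor:power} we may use dominated convergence, and obtain
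\[
 S(1)\le\lim_{z\to\infty}\frac{S(z)}{z^{d/2}}=\int_1^\infty\Big(1-\frac1\lambda\Big)\frac{\d\lambda}{\lambda^{d/2}}\ \Lcl\int U^{d/2}\,\d x=\frac4{d(d-2)}\Lcl\int U^{d/2}\,\d x .
\]
The computation in the proof of Corollary~\ref{cor:power} identifies the right hand side with the phase-space integral in \eqref{eq:laplace}.

A general $0\le U\in L^{d/2}$ is the limit in $L^{d/2}$ of non-negative functions in $C_c^\infty$. By Sobolev's inequality the compact operators $K$ then converge in norm. As $\Psi$ vanishes near zero, $S(z)$ converges for each $z$. So the monotonicity and \eqref{eq:laplace} carry over.

Finally, if $V_-\in L^{d/2}$, then $\Psi(z)N(p^2+V)\le\tr\Psi(z|p|^{-1}V_-|p|^{-1})$ for $z>1$, as in the proof of Theorem~\ref{thm:count}. Together with \eqref{eq:laplace} this gives \eqref{eq:CLR} with the factor \eqref{eq:Dd}. The numerical values are those of Section~\ref{sec:power}, and the limit follows from \eqref{eq:simple}.\qed

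\section{Existence of bound states: proof of Theorem \ref{thm:weak}}\label{sec:weak}

Assume \eqref{eq:thick}, and let $V\le0$ be non-trivial. Choose $R$ with $\int_{B_R(0)}|V|>0$ and put $\delta=1/R$. A unit ball is covered by a fixed number of balls of radius $\delta$, so \eqref{eq:thick} also holds with radius $\delta$. For $\xi\in\R^d$ and $\veps>0$ let
\[
 \widehat u=\frac{\id_{B_\delta(\xi)}}{T+\veps},\qquad M=\int\widehat u\,\d\eta .
\]
We can choose $\xi$ and $\veps$ so that $M$ is as large as we like. On the one hand, $\ft[u]\le M$. On the other hand, for $|x|\le R$,
\[
 |u(x)|\ge(2\pi)^{-d/2}\int\cos\big((\eta-\xi)\cdot x\big)\,\widehat u(\eta)\,\d\eta\ge(2\pi)^{-d/2}M\cos1 .
\]
Hence $\int|V||u|^2\ge cM^2$ with $c>0$ independent of $M$, and this exceeds $\ft[u]$ for large $M$.

Conversely, suppose that the supremum in \eqref{eq:thick} is a finite number $\Lambda$. Let $\chi\in C_c^\infty(B_1(0))$ be non-zero with $0\le\chi\le1$, and let $\varphi$ be its inverse Fourier transform. For $u\in\calQ(T)$, the Cauchy--Schwarz inequality gives
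\[
 |\chi*\widehat u(\xi)|^2\le\Lambda\int\chi(\xi-\eta)\,T(\eta)|\widehat u(\eta)|^2\,\d\eta .
\]
Integrating over $\xi$ yields $\|\varphi u\|^2\le(2\pi)^{-d}\Lambda\|\chi\|_1\,\ft[u]$. So $V=-\veps|\varphi|^2$ is non-trivial and has $N(T(p)+V)=0$ for small $\veps>0$.\qed

\appendix
\section{The admissible functions}\label{app:cone}

Since $\Phi(e^y)=2(\sinh y-y)_+$, the following lemma shows that b) implies c) in Theorem~\ref{thm:trace}.

\begin{lemma}\label{lem:cone}
Let $f:\R\to[0,\infty)$ be continuous with $f(y)\to0$ as $y\to-\infty$, and suppose that $\rho=f''''-f''$ is a non-negative measure. Then, for some $b\ge0$,
\[
 f(y)=be^y+\int\big(\sinh(y-c)-(y-c)\big)_+\,\d\rho(c).
\]
\end{lemma}

\begin{proof}
The distribution $h=f''-f$ is a convex function, so $f\in C^2$. For every test function $\chi$, the convolution $h*\chi=f*(\chi''-\chi)$ tends to zero at $-\infty$. Being convex, $h$ has a limit at $-\infty$, which must therefore be zero. Hence $h(y)=\int(y-c)_+\,\d\rho(c)\ge0$.

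Put $k=e^{-y}(f'+f)$. Then $k'=e^{-y}h\ge0$ and $(e^yf)'=e^{2y}k$. If $k(y_0)<0$ for some $y_0$, then $e^yf$ is strictly decreasing on $(-\infty,y_0)$. This is impossible for a non-negative function which vanishes at $-\infty$. So $k\ge0$, and $k(y)=2b+\int_{-\infty}^ye^{-t}h(t)\,\d t$ with $b\ge0$. Integrating once more,
\[
 f(y)=e^{-y}\int_{-\infty}^ye^{2t}k(t)\,\d t=be^y+\int_{-\infty}^y\sinh(y-t)\,h(t)\,\d t .
\]
The claim follows from Tonelli's theorem and $\int_c^y\sinh(y-t)(t-c)\,\d t=\sinh(y-c)-(y-c)$.
\end{proof}

\end{document}
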